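\documentclass{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\clip}{clip}

\title{Minimax estimation of optimal transport maps\\ in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that smooth optimal transport maps can be estimated at the minimax rate in nearly linear time. For every H\"older smoothness $\alpha>1$, our algorithm makes one pass over $n$ samples from each measure and uses $\mathrm{poly}(d)\,n\log^3n$ operations. The potential is assumed to be strongly convex, but the source may be any compactly supported measure on $\R^d$. If its support has dimension $k\le d$, the squared error is at most $\mathrm{poly}(d)\,n^{-\min\{1/2,\;2\alpha/(2\alpha-2+k)\}}$, and we prove that this rate is optimal. For regular sources, the same algorithm attains the rate $n^{-\min\{1,\;2\alpha/(2\alpha-2+k)\}}$ of H\"utter and Rigollet. Each bound carries one logarithmic factor in one borderline dimension. The method adapts to unknown $k$ and $\alpha$, and extends to general smooth costs. It is a variance-reduced stochastic gradient method for the semi-dual problem, built on a relaxed Legendre transform that can be computed without convexity.
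\end{abstract}

\section{Introduction}

An optimal transport map between probability measures $P$ and $Q$ on $\R^d$ is a solution $T_0$ of Monge's problem
\[
\min_{T:\,T_\sharp P=Q}\int\tfrac12|x-T(x)|^2\dd P(x).
\]
A statistician sees only independent samples $X_1,\dots,X_n\sim P$ and $Y_1,\dots,Y_n\sim Q$, with no pairing between them. Suppose that $T_0\in\cC^\alpha$ is the gradient of a strongly convex function, and that $P$ has a density bounded above and below on a regular domain. \citet{HR} proved that the best possible value of $\E\|\hat T-T_0\|^2_{L^2(P)}$ is then, up to logarithms,
\begin{equation}\label{eq:hr}
n^{-\frac{2\alpha}{2\alpha-2+d}}\vee n^{-1}.
\end{equation}

The estimators known to reach \eqref{eq:hr} are expensive. That of \citet{HR} optimizes over wavelet expansions under a convexity constraint, and is implemented on a grid of size exponential in $d$. Smooth plug-in estimators \citep{DGS,MBNW,BM} require a transport problem to be solved between two density estimates. Kernel sums of squares \citep{MVBVR} come close to \eqref{eq:hr} through a semidefinite program, but only when the smoothness is large compared with $d$.

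\citet{PNW} took computation as their starting point. They showed that the entropic map, which Sinkhorn's algorithm computes in time $n^{2+o_d(1)}$, has risk of order at most $n^{-(\alpha+1)/(2(d+\alpha+1))}\log n$ for $\alpha\le3$. They conjectured that an entropic estimator can be minimax optimal, at least for small $\alpha$, and that the conditions on the densities and their supports are largely unnecessary. \citet{MBNW} ask more generally whether any minimax estimator runs in time polynomial in $d$, and the search for cheaper optimal estimators is among the open problems listed by \citet{BMW}.

We give an estimator that is minimax optimal for every $\alpha>1$, runs in time $\mathrm{poly}(d)\,n\log^3 n$, and needs no density. It is not entropic. If the support of $P$ has covering dimension $k\le d$, then, apart from a logarithm in a borderline case of each line,
\[
\E\|\hat T-T_0\|^2_{L^2(P)}\le \mathrm{poly}(d)\times
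\begin{cases}
n^{-\frac{2\alpha}{2\alpha-2+k}}\vee n^{-1/2}&\text{for every $P$,}\\[2pt]
n^{-\frac{2\alpha}{2\alpha-2+k}}\vee n^{-1}&\text{for regular $P$.}
\end{cases}
\]
Both rates are optimal, and the algorithm is told neither $k$ nor which case holds. In particular, when $d>2\alpha+2$ the rate \eqref{eq:hr} holds for all compactly supported sources, including singular ones and those with disconnected support.

The closest statistical results are those of \citet{DNP}, who prove oracle inequalities over general classes of potentials under a Poincar\'e inequality and cover measures on manifolds, and of \citet{DLX}, who weaken the conditions on the measures further. Both analyze minimizers of the empirical semi-dual problem, whereas our bounds concern the output of an explicit algorithm. Stochastic gradient methods for dual transport problems were developed by \citet{GCPB}, and \citet{GGVW} proved them minimax optimal in the semi-discrete setting.

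Like \citet{HR}, we fit a multiscale expansion of the potential by means of the semi-dual. Three ingredients make this fast.
\begin{enumerate}
\item We use an expansion in which smoothness is a box constraint and each point meets only $\mathrm{poly}(d)$ terms per scale. It is built on the shifted grids of \citet{Chan}. Gradient descent on all scales at once has a precedent in online regression \citep{GG}.
\item We never enforce convexity, although the Legendre transform of a nonconvex function is hard to compute. Where the current potential lacks curvature, we replace the maximizer in the transform by \emph{two} nearby points and add a reward for their spread. The strong convexity of the true potential pays for this reward.
\item We show that the same strong convexity controls the distance from these points to the unobserved preimage $T_0^{-1}(Y)$. This lets us use streaming variance reduction \citep{JZ,FGKS}, although the objective is in general neither smooth nor strongly convex in the coefficients.
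\end{enumerate}

\subsubsection*{Paper outline}
Section~\ref{sec:background} describes the semi-dual and the expansion. The estimator and the main theorems are in Section~\ref{sec:main}, and the risk bounds are proved in Sections~\ref{sec:population} and~\ref{sec:sample}. Section~\ref{sec:adaptive} treats unknown smoothness, general costs, unbounded supports and the Wasserstein distance. Section~\ref{sec:computation} bounds the running time.

\subsubsection*{Notation}
We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm of a matrix, and $B_r(a)$ for a closed ball. Throughout, $\alpha>1$, $s=\alpha+1$, $p=\lceil\alpha\rceil$ and $q=d+1$. The bound $\|f\|_{\cC^s}\le R$ means that the partial derivatives of $f:\R^d\to\R$ of order at most $p$ are bounded by $R$, and that those of order $p$ are $(s-p)$-H\"older with constant $R$.

Our assumptions involve parameters $A,R\ge1$ and $\mu\in(0,1]$. We set $\kappa=\mu/32$ and write
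\[
u\lesssim v\quad\text{if}\quad u\le(d+A+R+\mu^{-1})^{C_\alpha}\,v,
\]
where $C_\alpha$ depends only on $\alpha$ and is bounded on compact subsets of $(1,\infty)$. \emph{Thus $\lesssim$ never hides an exponential dependence on $d$ or $k$.} Except in the lower bounds, $c,c_0,C,C_1$ denote positive constants that are $\gtrsim1$ and $\lesssim1$. Running times count operations on real numbers, including square roots and rounding.

\section{Background on optimal transport and multiscale expansions}\label{sec:background}

\subsection{The semi-dual problem}
Write $\sigma(x,y)=\ip xy$. If $Q=(\nabla\varphi_0)_\sharp P$ with $\varphi_0$ convex, then $T_0=\nabla\varphi_0$ is optimal, and $\varphi_0$ minimizes
\[
\int\varphi\dd P+\int\varphi^*\dd Q,\qquad \varphi^*(y)=\sup_z\{\sigma(z,y)-\varphi(z)\}
\]
\citep[see][]{Vil}. Suppose that $\varphi=\ip\theta\Phi$ for a vector of functions $\Phi$, and that $z(y)$ attains the supremum. Then $\E[\Phi(X)-\Phi(z(Y))]$ is a subgradient in $\theta$, and it can be estimated from unpaired data. Our algorithm follows a computable substitute for this vector.

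\subsection{A sparse multiscale expansion}\label{sec:expansion}
Fix a piecewise polynomial $\cC^3$ function $\omega:\R\to[0,1]$, with first three derivatives $\lesssim1$, such that $\omega(t)=1$ for $|t|\le\frac12-\frac1{2q}$ and $\omega(t)=0$ for $|t|\ge\frac12-\frac1{4q}$. For $u$ in one of the $q$ lattices $\mathbb Z^d+\frac iq(1,\dots,1)$, $0\le i\le d$, let
\[
\chi_u(x)=\prod_{l=1}^d\omega(x_l-u_l),\qquad \pi_u=\frac{\chi_u}{\sum_{u'}\chi_{u'}}.
\]
An \emph{$h$-cube} is a set $hu+h[-\frac12+\frac1{4q},\frac12-\frac1{4q}]^d$. It contains the support of $\pi_u(\cdot/h)$.

\begin{lemma}\label{lem:cubes}
The functions $\pi_u$ form a partition of unity on $\R^d$, and their derivatives of order at most three are $\lesssim1$. A set of $\ell^\infty$-diameter less than $h/(2q)$ meets at most $q$ of the $h$-cubes.
\end{lemma}

Let $h_j=2^{-j}h_0$, with $h_0\le1$ to be chosen. A \emph{cell} of level $0$ is an $h_0$-cube, and its window is $W=\pi_u(\cdot/h_0)$. A cell of level $j\ge1$ is a nonempty intersection of an $h_j$-cube and an $h_{j-1}$-cube, indexed by the pair $(u,u')$, and its window is $W=\pi_u(\cdot/h_j)\pi_{u'}(\cdot/h_{j-1})$. The \emph{atoms} of a cell of level $j$ are the functions
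\[
x\mapsto W(x)\,(x/h_j-u)^\gamma,
\]
where $\gamma$ is a multi-index of degree at most $p$. At each level, a point lies in at most $q^2$ cells, which carry at most $q^{p+2}$ atoms. Atoms are bounded by $1$. Their derivatives of order $i\le3$ are $\lesssim h_j^{-i}$, with constants independent of $h_0$.

Set $b_0=R$ and $b_j=bh_j^s$ for $j\ge1$. A series of atoms is \emph{admissible} if its coefficients of level $j$ lie in $[-b_j,b_j]$ for every $j$.

\begin{lemma}\label{lem:expansion}
One can choose $b\lesssim1$ and $h_0\gtrsim1$ so that the following hold.
\begin{enumerate}
\item[(a)] Every $f$ with $\|f\|_{\cC^s}\le R$ is the sum of an admissible series.
\item[(b)] The sum $f$ of an admissible series satisfies $|f|,|\nabla f|,\|\nabla^2f\|\lesssim1$ and $\|\nabla^2f(x)-\nabla^2f(x')\|\lesssim|x-x'|^\iota$, where $\iota=1\wedge\frac{\alpha-1}2$. Its part of level $j$ has gradient $\lesssim2^{-j\alpha}$.
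\item[(c)] If an admissible series has no terms of level $0$, then $\|\nabla^2f\|\le\kappa$.
\end{enumerate}
\end{lemma}
Both lemmas are proved in Appendix~\ref{app:omitted}.

\section{Estimator and main results}\label{sec:main}

Let $1\le k\le d$ be an integer. We work under two assumptions.
\begin{description}
\item[(A1)] $P$ is supported in a convex set $\Omega\subseteq B_R(0)$, and $Q=(T_0)_\sharp P$ with $T_0=\nabla\varphi_0$, where $\|\varphi_0\|_{\cC^{\alpha+1}}\le R$ and $\nabla^2\varphi_0\succeq\mu I$ on $\Omega$.
\item[(A2)] For every $t\in(0,1]$, $\supp P$ can be covered by at most $(A/t)^k$ balls of radius $t$.
\end{description}
Assumption \textbf{(A1)} is the usual regularity of the map. The support itself need not be convex. Assumption \textbf{(A2)} only names the dimension, since it always holds with $k=d$ and $A=3R$.

To describe regular sources, let
\[
\lambda_i(P)=\inf_{\mathcal V}\ \sup_{f\in\mathcal V\setminus\{0\}}\frac{\|\nabla f\|^2_{L^2(P)}}{\Var_P(f)},
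\]
where $\mathcal V$ ranges over the $i$-dimensional subspaces of $\cC^1(\R^d)$ on which $\Var_P$ is positive definite. The next assumption is optional.
\begin{description}
\item[(A3)] $\lambda_i(P)\ge i^{2/k}/A$ for all $i\ge1$.
\end{description}
By comparison with the Neumann Laplacian and Weyl's law, \textbf{(A2)} and \textbf{(A3)} hold for some $A$ if $P$ has a density bounded above and below on a bounded connected Lipschitz domain ($k=d$), or on a compact connected smooth $k$-dimensional submanifold. The first case is the setting of \citet{HR}. For a density between $1/\varrho$ and $\varrho$ on $[0,1]^d$, one can take $A=\varrho^2+2\sqrt d$.

\subsection{The estimator}\label{sec:estimator}
We first fix some constants. By Lemma~\ref{lem:expansion}, $\nabla^2\varphi_0\succeq\frac\mu2I$ on the convex set $\Omega+B_{r_0}(0)$ for some $r_0\in(0,1]$ with $r_0\gtrsim1$. Hence, for $x\in\supp P$, $y=T_0(x)$ and $\operatorname{dist}(z,\supp P)\le r_0$,
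\begin{equation}\label{eq:growth}
\big[\sigma(x,y)-\varphi_0(x)\big]-\big[\sigma(z,y)-\varphi_0(z)\big]\ge8\kappa|z-x|^2.
\end{equation}
The same lemma provides $1\le L\lesssim1$ and $\rho\gtrsim1$, with $2\rho\le r_0$ and $4\rho<h_0/(2q)$, with the following property. If $F=\sigma(\cdot,y)-f$, where $f$ is admissible and $y\in T_0(\supp P)$, then within distance $r_0$ of $\supp P$,
\begin{equation}\label{eq:regular}
|F|,\ |\nabla F|,\ \|\nabla^2F\|\le L,\qquad \|\nabla^2F(z)-\nabla^2F(z')\|\le\kappa\ \text{ whenever }|z-z'|\le2\rho.
\end{equation}
Set $r=\rho\sqrt{\kappa/(8L)}\le\rho/2$. These constants, and the step size $\eta$ chosen in Proposition~\ref{prop:epoch}, depend only on $(\alpha,d,R,\mu)$. Each step below uses fresh observations.

\paragraph{Step 1: anchors.}
Take $n_0=\lfloor n/4\rfloor$ observations from $P$. From each $(r/\sqrt d)$-cube that contains one of them, select one. Call the resulting set $\cA$, and put
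\[
V=\bigcup_{a\in\cA}B_r(a),\qquad U=\bigcup_{a\in\cA}B_{2\rho}(a),\qquad N=\lfloor n_0/|\cA|\rfloor\ge1.
\]

\paragraph{Step 2: dictionary.}
Keep a cell of level $0$ if it meets $a+[-2\rho,2\rho]^d$ for some $a\in\cA$. Take $N$ observations from $P$, and keep a cell of level $j\ge1$ if it contains at least $4^{j(\alpha-1)}$ of them. Let $\Phi$ be the vector of the atoms of all kept cells. Let $M_j$ be the number of these atoms of level $j$, and $M=\sum_jM_j$. We write
\[
\Theta=\prod_j[-b_j,b_j]^{M_j},\qquad\varphi_\theta=\ip\theta\Phi,
\]
and denote by $\theta^{(j)}$ the block of $\theta$ of level $j$.

\paragraph{The relaxed Legendre transform.}
Given $\theta\in\Theta$ and $y$, let $F=\sigma(\cdot,y)-\varphi_\theta$. For each anchor $a$, define a pair $(z_a,w_a)$ as follows.
\begin{itemize}
\item If $\nabla^2F(a)\prec-2\kappa I$, then $F$ is $\kappa$-strongly concave on $B_{2r}(a)$, by \eqref{eq:regular}. Use projected gradient ascent to find a point $z_a$ that maximizes $F$ on this ball to within $1/n$. Set $w_a=0$.
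\item Otherwise, find a unit vector $v$ with $v^\top\nabla^2F(a)v\ge-2\kappa$. Set $w_a=\rho v$ and $z_a=a+2r\nabla F(a)/|\nabla F(a)|$, with $z_a=a$ if the gradient vanishes.
\end{itemize}
Let $(z,w)$ be the pair with the largest \emph{score}
\[
\tfrac12F(z+w)+\tfrac12F(z-w)+2\kappa|w|^2,
\]
breaking ties in a fixed order. Note that $z\pm w\in U$. Denote the largest score by $\psi_\theta(y)$, and set
\[
\Psi_\theta(y)=\tfrac12\Phi(z+w)+\tfrac12\Phi(z-w).
\]

\paragraph{Step 3: epochs.}
An \emph{epoch} of length $m$ started at $\vartheta\in\Theta$ first uses $m$ observations from each measure to form
\[
\hat G=\frac1m\sum_{i=1}^m\big(\Phi(X_i)-\Psi_\vartheta(Y_i)\big).
\]
It then sets $\theta_1=\vartheta$ and, with further observations $Y'_1,\dots,Y'_m$ from $Q$, iterates
\begin{equation}\label{eq:update}
v_t=\hat G+\Psi_\vartheta(Y_t')-\Psi_{\theta_t}(Y_t'),\qquad
\theta_{t+1}^{(j)}=\clip_j\big(\theta_t^{(j)}-\eta2^{-js}v_t^{(j)}\big).
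\end{equation}
Here $\clip_j$ projects each coordinate onto $[-b_j,b_j]$. The epoch returns $\theta_\tau$, where $\tau$ is uniform on $\{1,\dots,m\}$ and independent of the data.

Starting from $0$, run consecutive epochs of lengths $1,2,4,\dots,2^{E-1}$, where $E=\lfloor\log_2(N+1)\rfloor$. If $\hat\theta$ is the last output, our estimator is
\[
\hat T=\nabla\varphi_{\hat\theta}.
\]
At most $3n/4$ observations from each measure have been used.

\subsection{Main results}
Let $\ell_n=\min\{\log n,\ 1+|k-2\alpha-2|^{-1}\}$. This is bounded in $n$ unless $k=2\alpha+2$.

\begin{theorem}\label{thm:main}
Let $\alpha>1$ and $n\ge4$. The estimator $\hat T$ is computed in $\lesssim n\log^3n$ operations, and is evaluated at a point in $\lesssim\log^2n$ operations. Under \textbf{(A1)} and \textbf{(A2)},
\begin{equation}\label{eq:general}
\E\|\hat T-T_0\|^2_{L^2(P)}\lesssim\ell_n\Big(n^{-\frac{2\alpha}{2\alpha-2+k}}\vee n^{-1/2}\Big).
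\end{equation}
If \textbf{(A3)} also holds, then
\begin{equation}\label{eq:fast}
\E\|\hat T-T_0\|^2_{L^2(P)}\lesssim
\begin{cases}
n^{-1}&k=1,\\
n^{-1}\log n&k=2,\\
n^{-\frac{2\alpha}{2\alpha-2+k}}&k\ge3.
\end{cases}
\end{equation}
\end{theorem}

No estimator improves on these powers of $n$, whatever its running time.

\begin{theorem}\label{thm:lower}
Let $\alpha>1$, $1\le k\le d$ and $\mu\le1/2$, and let $A$ and $R$ be large enough in terms of $\alpha$ and $d$. There is $c=c(\alpha,d)>0$ such that, even when $P$ is known, the minimax value of $\E\|\hat T-T_0\|^2_{L^2(P)}$ is at least
\begin{enumerate}
\item[(a)] $c\,\big(n^{-\frac{2\alpha}{2\alpha-2+k}}\vee n^{-1}\big)$ under \textbf{(A1)} to \textbf{(A3)};
\item[(b)] $c\,\big(n^{-\frac{2\alpha}{2\alpha-2+k}}\vee n^{-1/2}\big)$ under \textbf{(A1)} and \textbf{(A2)}.
\end{enumerate}
\end{theorem}
Part (a) is the construction of \citet{HR} on a $k$-dimensional face of the cube. The term $n^{-1/2}$ in (b) comes from a source spread along one orbit of the map. Both proofs are in Appendix~\ref{app:lower}.

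\begin{remark}\label{rem:subsample}
Steps 2 and 3 use only about a fraction $1/|\cA|$ of the data. The number of anchors is bounded in $n$ but may be exponential in $k$. Since the exponents of $n$ in Theorem~\ref{thm:main} are at most $2\alpha/k$ in absolute value, discarding these data costs only a polynomial factor in the risk. The proof of the risk bounds also applies with $N=n_0$, and the running time is then $\lesssim|\cA|\,n\log^3n$. As the minimax rate dictates, the bounds are informative only when $n$ is exponential in $k$.
\end{remark}

The proof has two parts. Section~\ref{sec:population} shows that the mean update moves the coefficients toward those of $\varphi_0$. Section~\ref{sec:sample} deduces that each epoch divides the error by four, up to a statistical term.

\section{Population estimates}\label{sec:population}

In this section we condition on Steps 1 and 2. Expand $\varphi_0$ by Lemma~\ref{lem:expansion}(a). Let $\theta^\circ\in\Theta$ collect the coefficients of the kept atoms, and let $g$ be the sum of the discarded terms of levels $j\ge1$. The discarded cells of level $0$ do not meet $U$, so
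\begin{equation}\label{eq:comparator}
\varphi_{\theta^\circ}=\varphi_0-g\ \text{ on }U,\qquad\|\nabla^2g\|\le\kappa\ \text{ on }\R^d.
\end{equation}
Define the approximation errors
\[
\beta_0=P(V^c)+n^{-1},\qquad\beta=\beta_0+\|\nabla g\|^2_{L^2(P)}.
\]
Since $V$ lies in the interior of $U$, we have $\|\nabla\varphi_{\theta^\circ}-\nabla\varphi_0\|^2_{L^2(P)}\lesssim\beta$.

For $x\in\supp P$ and $y=T_0(x)$, let $(z,w)$ be the pair selected by the relaxed transform at $(\theta,y)$. Put
\[
\Delta_\theta(x)=\varphi_\theta(x)+\psi_\theta(y)-\sigma(x,y),\qquad
D_\theta(x)^2=\tfrac12\sum_\pm|z\pm w-x|^2=|z-x|^2+|w|^2.
\]
We will bound the following quantity, which dominates the squared error of the map:
\[
\cE(\theta)=\int\Big(|\nabla\varphi_\theta-\nabla\varphi_0|^2+|\Delta_\theta|+D_\theta^2\Big)\dd P.
\]
By \eqref{eq:growth}, \eqref{eq:regular} and Lemma~\ref{lem:expansion}(b), all three integrands are $\lesssim1$.

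For the exact Legendre transform of a smooth potential, the duality gap controls the error of the gradient \citep[Proposition 10]{HR}. The relaxed transform keeps this property.

\begin{lemma}\label{lem:gap}
There is a constant $C_1$ such that, for all $\theta\in\Theta$,
\begin{equation}\label{eq:gap}
\int\big(|\nabla\varphi_\theta-\nabla\varphi_0|^2+|\Delta_\theta|\big)\dd P\lesssim\int\Delta_\theta\dd P+C_1\beta_0.
\end{equation}
\end{lemma}
\begin{proof}
Fix $x\in V\cap\supp P$, and let $y=T_0(x)$ and $F=\sigma(\cdot,y)-\varphi_\theta$. We claim that the score of each anchor $a$ is at least $\max_{B_{2r}(a)}F-1/n$. This is clear in the concave case. In the other case, $F$ differs from its linearization at $a$ by at most $2Lr^2$ on $B_{2r}(a)$, and $z_a$ maximizes that linearization. Therefore
\[
F(z_a)\ge\max_{B_{2r}(a)}F-4Lr^2=\max_{B_{2r}(a)}F-\tfrac12\kappa\rho^2.
\]
Moreover, $v^\top\nabla^2F\,v\ge-3\kappa$ on $B_{2\rho}(a)$ by \eqref{eq:regular}, so
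\[
\tfrac12F(z_a+\rho v)+\tfrac12F(z_a-\rho v)\ge F(z_a)-\tfrac32\kappa\rho^2.
\]
The reward $2\kappa\rho^2$ makes up both losses, which proves the claim.

Choose $a$ with $x\in B_r(a)$. The point $x'=x+\frac rL\nabla F(x)$ lies in $B_{2r}(a)$, and Taylor's theorem gives $F(x')\ge F(x)+\frac r{2L}|\nabla F(x)|^2$. The first-order condition in \eqref{eq:growth} shows that $\nabla F(x)=\nabla\varphi_0(x)-\nabla\varphi_\theta(x)$. Hence
\[
\Delta_\theta(x)=\psi_\theta(y)-F(x)\ge\frac r{2L}|\nabla\varphi_\theta(x)-\nabla\varphi_0(x)|^2-\frac1n.
\]
It follows that the integrand on the left of \eqref{eq:gap} is $\lesssim\Delta_\theta+2/n$ on $V$. Outside $V$, all terms are $\lesssim1$.
\end{proof}

Let $G(\theta)=\int\Phi\dd P-\int\Psi_\theta\dd Q$. Our main inequality is the following. It uses no property of $P$ beyond \eqref{eq:growth} and \eqref{eq:regular}.

\begin{proposition}\label{prop:coercive}
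There are constants $c_0$ and $C$ such that, for all $\theta\in\Theta$,
\[
\ip{G(\theta)}{\theta-\theta^\circ}\ge c_0\cE(\theta)-C\beta.
\]
\end{proposition}
\begin{proof}
Since $Q=(T_0)_\sharp P$, the left side is the $P$-integral of
\[
H(x)=\ip{\Phi(x)-\Psi_\theta(T_0(x))}{\theta-\theta^\circ}.
\]
Lemma~\ref{lem:expansion}(b) gives $|H|\lesssim1$. Fix $x\in V\cap\supp P$ and $y=T_0(x)$, and let $F=\sigma(\cdot,y)-\varphi_\theta$ and $F^\circ=\sigma(\cdot,y)-\varphi_{\theta^\circ}$. As $\varphi_\theta-\varphi_{\theta^\circ}=F^\circ-F$,
\begin{align*}
H(x)&=\tfrac12\sum_\pm\big(F(z\pm w)-F(x)\big)+\tfrac12\sum_\pm\big(F^\circ(x)-F^\circ(z\pm w)\big)\\
&=\Delta_\theta(x)-2\kappa|w|^2+\tfrac12\sum_\pm\big(F^\circ(x)-F^\circ(z\pm w)\big).
\end{align*}
For any $z'\in U$, \eqref{eq:growth}, \eqref{eq:comparator} and Young's inequality give
\begin{align*}
F^\circ(x)-F^\circ(z')&\ge8\kappa|z'-x|^2+g(x)-g(z')\\
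&\ge8\kappa|z'-x|^2-|\nabla g(x)|\,|z'-x|-\tfrac\kappa2|z'-x|^2\\
&\ge7\kappa|z'-x|^2-\tfrac1{2\kappa}|\nabla g(x)|^2.
\end{align*}
Apply this to $z'=z\pm w$, and use $|w|^2\le D_\theta(x)^2$, to obtain
\[
H(x)\ge\Delta_\theta(x)+5\kappa D_\theta(x)^2-\tfrac1{2\kappa}|\nabla g(x)|^2.
\]
Integrating, we find $\int H\dd P\ge\int\Delta_\theta\dd P+5\kappa\int D_\theta^2\dd P-C\beta$. Lemma~\ref{lem:gap} completes the proof.
\end{proof}

\section{Two-sample estimates}\label{sec:sample}

We continue to condition on Steps 1 and 2 until the proof of Theorem~\ref{thm:main}. We may realize each observation from $Q$ as $Y=T_0(\tilde X)$, where the unobserved points $\tilde X\sim P$ are independent of each other and of the observations from $P$. Define
\[
\Gamma=\sum_j2^{-js}M_j\ge1,\qquad
\delta(m)=\frac\Gamma m+\min\bigg\{\sum_j2^{-js}\sqrt{\frac{M_j}m},\ \ \frac1m\sum_{i=1}^M\frac1{\lambda_i(P)}\bigg\}.
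\]
The dominant noise is controlled by an offset complexity, in the sense of \citet{LRS}.

\begin{lemma}\label{lem:offset}
Let $\xi=\frac1m\sum_{i=1}^m(\Phi(\tilde X_i)-\Phi(X_i))$. For any $c\gtrsim1$,
\[
\E\sup_{\theta\in\Theta}\Big\{\ip\xi{\theta-\theta^\circ}-c\|\nabla\varphi_\theta-\nabla\varphi_{\theta^\circ}\|^2_{L^2(P)}\Big\}\lesssim\delta(m).
\]
\end{lemma}
\begin{proof}
Each block of $\Phi(x)$ has $\lesssim1$ nonzero entries, so $\E|\xi^{(j)}|^2\lesssim1/m$. The supremum is at most $\sum_j2b_j\sqrt{M_j}\,|\xi^{(j)}|$, and $b_j\lesssim2^{-js}$. This gives the first term in the minimum.

For the second, we may assume that $\lambda_1(P)>0$. On the span of the atoms, consider the functional $\zeta(f)=\frac1m\sum_i(f(\tilde X_i)-f(X_i))$. If $\|\nabla f\|_{L^2(P)}=0$, then $\Var_P(f)=0$ and $\zeta(f)=0$ almost surely. Modulo such functions, choose a basis $f_1,\dots,f_{M'}$, with $M'\le M$, whose gradients are orthonormal in $L^2(P)$ and which diagonalizes the covariance form. Order it by decreasing variance. Testing the definition of $\lambda_i(P)$ on the span of $f_1,\dots,f_i$ gives $\Var_P(f_i)\le1/\lambda_i(P)$. The supremum of $\zeta(f)-c\|\nabla f\|^2_{L^2(P)}$ over the span of the atoms is $\sum_i\zeta(f_i)^2/(4c)$. Finally, $\E\zeta(f_i)^2=2\Var_P(f_i)/m$.
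\end{proof}

\begin{proposition}\label{prop:epoch}
There is a step size $\eta\gtrsim1$, depending only on $(\alpha,d,R,\mu)$, such that the output $\theta^+$ of an epoch of length $m$ started at any $\vartheta\in\Theta$ satisfies
\[
\E\,\cE(\theta^+)\le\tfrac14\cE(\vartheta)+C\big(\beta+\delta(m)\big).
\]
\end{proposition}
\begin{proof}
Constants do not depend on $\eta\le1$ until the last line. Introduce the dual norms
\[
\|\theta\|_+^2=\sum_j2^{js}|\theta^{(j)}|^2,\qquad\|v\|_-^2=\sum_j2^{-js}|v^{(j)}|^2.
\]
Then $\|\theta-\theta^\circ\|_+^2\lesssim\Gamma$ on $\Theta$, and $\|\Phi(x)\|_-\lesssim1$. Atoms of level $j$ have Lipschitz constant $\lesssim2^j$, and $s>2$, so
\[
\|\Phi(x)-\Phi(x')\|_-^2\lesssim\sum_j2^{j(2-s)}|x-x'|^2\lesssim|x-x'|^2.
\]
Consequently, for every $\theta\in\Theta$,
\begin{equation}\label{eq:selfbound}
\int\|\Phi(x)-\Psi_\theta(T_0(x))\|_-^2\dd P(x)\lesssim\int D_\theta^2\dd P\le\cE(\theta).
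\end{equation}
By Jensen's inequality, $\|G(\vartheta)\|_-^2\lesssim\cE(\vartheta)$, and so $\E\|\hat G\|_-^2\lesssim\cE(\vartheta)+1/m$. Add and subtract $\Phi(\tilde X'_t)$ in the definition of $v_t$, where $Y'_t=T_0(\tilde X'_t)$. Since $\tilde X_t'$ is independent of $\theta_t$, \eqref{eq:selfbound} yields
\begin{equation}\label{eq:variance}
\E\|v_t\|_-^2\lesssim\cE(\vartheta)+\E\,\cE(\theta_t)+1/m.
\end{equation}

Clipping moves no coordinate away from $\theta^\circ$, so
\[
\|\theta_{t+1}-\theta^\circ\|_+^2\le\|\theta_t-\theta^\circ\|_+^2-2\eta\ip{v_t}{\theta_t-\theta^\circ}+\eta^2\|v_t\|_-^2.
\]
Given $\hat G$ and $Y_1',\dots,Y'_{t-1}$, the mean of $v_t$ is $G(\theta_t)-(G(\vartheta)-\hat G)$. Averaging over $t$, taking expectations and using \eqref{eq:variance}, we obtain
\begin{equation}\label{eq:regret}
\E\ip{G(\theta^+)}{\theta^+-\theta^\circ}\le\frac{C\Gamma}{\eta m}+C\eta\big(\cE(\vartheta)+\E\,\cE(\theta^+)\big)+\E\ip{G(\vartheta)-\hat G}{\theta^+-\theta^\circ}.
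\end{equation}

To bound the last term, write $G(\vartheta)-\hat G=\xi+\xi'$, with $\xi$ as in Lemma~\ref{lem:offset} and
\[
\xi'=G(\vartheta)-\frac1m\sum_{i=1}^m\big(\Phi(\tilde X_i)-\Psi_\vartheta(Y_i)\big).
\]
The vector $\xi'$ is an average of independent centered terms, so $\E\|\xi'\|_-^2\lesssim\cE(\vartheta)/m$ by \eqref{eq:selfbound}. By Young's inequality,
\[
\E\ip{\xi'}{\theta^+-\theta^\circ}\le\frac{\eta m}2\E\|\xi'\|_-^2+\frac{\E\|\theta^+-\theta^\circ\|_+^2}{2\eta m}\le C\eta\,\cE(\vartheta)+\frac{C\Gamma}{\eta m}.
\]
Also, $\|\nabla\varphi_\theta-\nabla\varphi_{\theta^\circ}\|^2_{L^2(P)}\le2\cE(\theta)+C\beta$. Lemma~\ref{lem:offset} with $c=c_0/8$ therefore gives
\[
\E\ip\xi{\theta^+-\theta^\circ}\le\frac{c_0}4\E\,\cE(\theta^+)+C\big(\beta+\delta(m)\big).
\]
Insert both bounds in \eqref{eq:regret}, and apply Proposition~\ref{prop:coercive} to the left side:
\[
\frac{3c_0}4\E\,\cE(\theta^+)\le C\eta\big(\cE(\vartheta)+\E\,\cE(\theta^+)\big)+\frac C\eta\big(\beta+\delta(m)\big).
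\]
Neither $c_0$ nor $C$ involves $A$ or $k$. The claim follows on taking $\eta=1\wedge c_0/(8C)$.
\end{proof}

\begin{proof}[Proof of the risk bounds in Theorem~\ref{thm:main}]
We prove \eqref{eq:general} and \eqref{eq:fast} for the larger quantity $\E\,\cE(\hat\theta)$.

The function $m\delta(m)$ is nondecreasing, and $N/4\le2^{E-1}\le N$. Hence $\delta(2^{l-1})\le2^{E-l+2}\delta(N)$ for $l\le E$. Iterating Proposition~\ref{prop:epoch} gives, conditionally on Steps 1 and 2,
\begin{equation}\label{eq:oracle}
\E\,\cE(\hat\theta)\lesssim4^{-E}+\sum_{l=1}^E4^{l-E}\big(\beta+2^{E-l}\delta(N)\big)\lesssim\beta+\delta(N).
\end{equation}
It remains to bound the expectation of the right side.

\emph{Counting cells.} Cover $\supp P$ by balls of radius $h_j/(5q)$. By Lemma~\ref{lem:cubes}, each ball meets at most $q^2$ cells of level $j$. The same argument applies to the cubes of Step 1. By \textbf{(A2)}, there is thus $1\le\Lambda\lesssim1$ such that $\supp P$ meets at most $(\Lambda2^j)^k$ cells of level $j$ and at most $\Lambda^k$ cubes of Step 1. In particular $|\cA|\le\Lambda^k$, and
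\[
n_0\ge N\ge\Lambda^k\nu,\qquad\text{where }\nu:=\frac n{16\Lambda^{2k}}.
\]
Every power $n^{-e}$ that is a rate in \eqref{eq:general} or \eqref{eq:fast} has $e\le1$ and $ke\le2\alpha$. For these exponents,
\begin{equation}\label{eq:nu}
\nu^{-e}\le16\Lambda^{4\alpha}n^{-e}\lesssim n^{-e}.
\end{equation}
It therefore suffices to prove the bounds with $\nu^{-e}$ in place of $n^{-e}$. As $\cE\lesssim1$, we may assume that $\nu\ge1$.

Define the real number $J\ge0$ by $2^{J(2\alpha-2+k)}=\nu$, and let
\begin{equation}\label{eq:S}
S:=\sum_{0\le j\le J}\frac{2^{j(k-2)}}\nu+\sum_{j>J}4^{-j\alpha}\lesssim
\begin{cases}
\nu^{-1}&k=1,\\
\nu^{-1}\log n&k=2,\\
\nu^{-\frac{2\alpha}{2\alpha-2+k}}&k\ge3.
\end{cases}
\end{equation}
Note that $S\ge1/\nu$. For $k\le2$ we also have $S\lesssim(1+\log\nu)/\nu\lesssim\nu^{-1/2}$. So $S$ obeys both of the desired bounds.

\emph{Approximation error.} The cubes of Step 1 cover $\R^d$ and have diameter at most $r$. A point outside $V$ therefore lies in a cube containing none of the $n_0$ observations. Since $t(1-t)^{n_0}\le1/n_0$ on $[0,1]$, we get $\E P(V^c)\le\Lambda^k/n_0\le1/\nu$.

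Let $Z_j$ be the union of the discarded cells of level $j$. Lemma~\ref{lem:expansion}(b) gives $|\nabla g|\lesssim\sum_{j\ge1}2^{-j\alpha}\mathbf 1_{Z_j}$. This sum is at most twice its first nonzero term, so
\[
\|\nabla g\|^2_{L^2(P)}\lesssim\sum_{j\ge1}4^{-j\alpha}P(Z_j).
\]
A cell of mass $t>0$ receives a binomial number $K$ of the $N$ observations, and $\E(K+1)^{-1}\le1/(Nt)$. Markov's inequality gives
\[
t\,\mathbb P\big(K<4^{j(\alpha-1)}\big)\le2\cdot4^{j(\alpha-1)}/N.
\]
Summing over the cells that meet the support, we find $\E P(Z_j)\le1\wedge\big(2\cdot4^{j(\alpha-1)}2^{jk}/\nu\big)$. Hence $\E\beta\lesssim S$.

\emph{Stochastic error.} Each observation lies in at most $q^2$ cells per level, and $M_0\lesssim|\cA|$ by Lemma~\ref{lem:cubes}. Thus, almost surely,
\begin{equation}\label{eq:Mj}
\frac{M_j}N\lesssim\frac{2^{jk}}\nu\wedge4^{-j(\alpha-1)}\quad\text{for all }j\ge0,\qquad\text{and so}\qquad\frac MN\lesssim\frac{2^{Jk}}\nu.
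\end{equation}
Since $s>2$, this gives $\Gamma/N\lesssim S$. It also gives
\[
\sum_j2^{-js}\sqrt{\frac{M_j}N}\lesssim\nu^{-1/2}\sum_{j\le J}2^{j(k/2-\alpha-1)}+\sum_{j>J}4^{-j\alpha}
\lesssim\ell_n\Big(\nu^{-1/2}\vee\nu^{-\frac{2\alpha}{2\alpha-2+k}}\Big),
\]
because $\nu^{-1/2}2^{J(k/2-\alpha-1)}=4^{-J\alpha}=\nu^{-2\alpha/(2\alpha-2+k)}$. Together with \eqref{eq:oracle}, this proves \eqref{eq:general}.

Under \textbf{(A3)}, the other term in the minimum defining $\delta(N)$ is at most $AN^{-1}\sum_{i\le M}i^{-2/k}$. This is $\lesssim1/\nu$ for $k=1$, and $\lesssim(\log n)/\nu$ for $k=2$. For $k\ge3$, it is at most
\[
3A\Big(\frac MN\Big)^{1-2/k}N^{-2/k}\lesssim\frac{2^{J(k-2)}}\nu=\nu^{-\frac{2\alpha}{2\alpha-2+k}},
\]
by \eqref{eq:Mj} and $N\ge\nu$. This proves \eqref{eq:fast}.
\end{proof}

\section{Adaptive estimation and other extensions}\label{sec:adaptive}

The estimator adapts to $k$ and to \textbf{(A3)} by construction. To adapt to $\alpha$, we run it on a grid of values and compare the semi-dual objectives on held-out data. This selection criterion is due to \citet{VV}.

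\begin{theorem}\label{thm:adaptive}
Fix $1<\alpha_-<\alpha_+$, and let $n\ge16$. There is an estimator, depending only on $(\alpha_-,\alpha_+,R,\mu)$ and computed in $\lesssim n\log^4n$ operations, that satisfies the risk bounds of Theorem~\ref{thm:main} up to a factor $\log\log n$ for every $\alpha\in[\alpha_-,\alpha_+]$. The implicit exponents depend only on $\alpha_-$ and $\alpha_+$.
\end{theorem}
The proof is in Appendix~\ref{app:adaptive}.

Because we never impose convexity, the method is not tied to the quadratic cost. For other costs, \eqref{eq:growth} is a form of the strong $c$-concavity studied by \citet{GMT}.

\begin{theorem}\label{thm:costs}
Consider a measurable cost $-\sigma(x,y)$ such that each $\sigma(\cdot,y)$ is in $\cC^3(\R^d)$, with partial derivatives of order at most three bounded by $R$ and computable in unit time. Replace \textbf{(A1)} by the following condition: $Q=(T_0)_\sharp P$, and \eqref{eq:growth} holds with $r_0=1/R$ for some $\varphi_0$ with $\|\varphi_0\|_{\cC^{\alpha+1}}\le R$. Then Theorem~\ref{thm:main} holds with $\nabla\varphi_{\hat\theta}-\nabla\varphi_0$ in place of $\hat T-T_0$.
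\end{theorem}
\begin{proof}
The bounds on $\sigma$ and Lemma~\ref{lem:expansion} give \eqref{eq:regular}. The construction and its analysis in Sections~\ref{sec:population}, \ref{sec:sample} and~\ref{sec:computation} use $\sigma$ and $T_0$ only through \eqref{eq:growth}, \eqref{eq:regular} and $Q=(T_0)_\sharp P$.
\end{proof}
Condition \eqref{eq:growth} makes $T_0$ optimal and gives $\nabla_x\sigma(x,T_0(x))=\nabla\varphi_0(x)$. Suppose that this equation is solved by $T_0(x)=\Upsilon(x,\nabla\varphi_0(x))$, where $\Upsilon$ is known and $R$-Lipschitz in its second argument. Then $\Upsilon(x,\nabla\varphi_{\hat\theta}(x))$ estimates $T_0$ at the same rates.

We return to the quadratic cost for two further consequences.

\begin{corollary}[Unbounded support]
Suppose that $\int e^{|x|/R}\dd P\le2$ and $Q=(\nabla\varphi_0)_\sharp P$. Assume that $\varphi_0$ is $\mu$-strongly convex on $\R^d$, and that its $\cC^{\alpha+1}$ norm on $B_t(0)$ is at most $Rt^{b'}$ for all $t\ge1$. Then the time bounds of Theorem~\ref{thm:main}, and \eqref{eq:general} with $k=d$, are attained up to powers of $\log n$. The exponents may depend on $b'$.
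\end{corollary}
\begin{proof}
Let $t=2R\log n$, so that $P(B_t(0)^c)\le2/n^2$. Let $P_t$ be $P$ conditioned on $B_t(0)$, and multiply $\varphi_0$ by a smooth cutoff equal to $1$ on $B_{t+1}(0)$. Then $P_t$ satisfies \textbf{(A1)} and \textbf{(A2)} with $k=d$ and parameters polynomial in $d$, $R$ and $t$. Run the algorithm with these parameters. With probability at least $1-4/n$, the samples coincide under a coupling with samples from $P_t$ and $(T_0)_\sharp P_t$. Whatever the data, $|\hat T|$ is $\lesssim$ a power of $\log n$, by Lemma~\ref{lem:expansion}(b). The exceptional event therefore contributes $\lesssim1/n$ to the risk, up to such a power. By the Cauchy--Schwarz inequality, so does the region $B_t(0)^c$.
\end{proof}

\begin{corollary}[Wasserstein distance]\label{cor:distance}
Assume \textbf{(A1)} and \textbf{(A2)}. With $N$ unused observations from each measure, let
\[
\hat W=\frac1N\sum_{i=1}^N\big(|X_i|^2+|Y_i|^2-2\varphi_{\hat\theta}(X_i)-2\psi_{\hat\theta}(Y_i)\big).
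\]
Then $\E|\hat W-W_2^2(P,Q)|$ obeys the bound in \eqref{eq:general}. In particular, for fixed $\alpha$ and $k<2\alpha+2$, expected error $\varepsilon\le1/2$ is achieved in $\lesssim\varepsilon^{-2}\log^3(1/\varepsilon)$ operations.
\end{corollary}
\begin{proof}
Given the training data and $\hat\theta$, the mean of $\hat W$ is $W_2^2(P,Q)-2\int\Delta_{\hat\theta}\dd P$, and its variance is $\lesssim1/N\le1\wedge\nu^{-1}$. Apply the bound on $\E\,\cE(\hat\theta)$ from Section~\ref{sec:sample}, together with \eqref{eq:nu}. The extra cost is that of $N$ relaxed transforms, which is bounded in Section~\ref{sec:time}.
\end{proof}

\section{Computational aspects}\label{sec:computation}

\subsection{Complexity of earlier estimators}
The nearest-neighbor estimator of \citet{MBNW} and the regression estimator of \citet{KKK} are optimal, up to logarithms, for Lipschitz maps. Both begin by solving a transport problem with $n^2$ variables, and their guarantees do not improve with further smoothness. The guarantee for the entropic map stops improving at $\alpha=3$, and one Sinkhorn iteration on the full cost matrix already takes time $n^2$. For densities with more than $2d$ derivatives, \citet{VMRBV} estimate $W_2^2$ at the rate $n^{-1/2}$ in time $\tilde O(n^{3.5})$. \citet{MVBVR} extend this approach to maps, with constants that may be exponential in $d$. See also \citet{JP} on the running time of distance estimation.

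\subsection{Complexity of our estimator}\label{sec:time}
\begin{proof}[Proof of the time bounds in Theorem~\ref{thm:main}]
Only levels with $4^{j(\alpha-1)}\le N$ can contain a kept cell, and there are $\lesssim\log n$ of these. The cubes that contain a given point are found by rounding in each of the $q$ lattices, and so are those that meet $a+[-2\rho,2\rho]^d$. Store the cells in a balanced search tree. Steps 1 and 2 then take $\lesssim n\log^2n$ operations, and the thresholds ensure that $M\lesssim|\cA|+N\lesssim n$. Finding the nonzero entries of $\Phi(x)$, or evaluating $\varphi_\theta$ and its first two derivatives at a point, takes $\lesssim\log^2n$ operations.

In the relaxed transform, an attempted Cholesky factorization of $-\nabla^2F(a)-2\kappa I$ either succeeds or produces the vector $v$, in $O(d^3)$ operations. In the concave case, each step of projected gradient ascent with step size $1/L$ contracts the distance to the maximizer by the factor $1-\kappa/L$. A fixed number $\lesssim\log n$ of steps therefore suffices. One transform thus costs $\lesssim|\cA|\log^3n$. The epochs use at most $3N$ transforms, and $N|\cA|\le n$.

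Finally, we avoid updating all $M$ coordinates in \eqref{eq:update}. The vector $v_t-\hat G$ has $\lesssim\log n$ nonzero entries. Any other coordinate $i$, of level $j$, is updated by the map $x\mapsto\clip_j(x-\eta2^{-js}\hat G_i)$, which is fixed during the epoch. On $[-b_j,b_j]$, the $l$-th iterate of this map is $x\mapsto\clip_j(x-l\eta2^{-js}\hat G_i)$. We store with each coordinate the time of its last update, and bring it up to date in constant time when it is accessed. Initializing $\hat G$ and writing out $\theta_\tau$ cost $\lesssim M$ per epoch, and there are $\lesssim\log n$ epochs.
\end{proof}

\section{Conclusion and future directions}
For smooth, strongly convex potentials, the minimax rate is attainable in nearly linear time, with constants polynomial in the ambient dimension. Regularity of the source improves the exponent only when $k<2\alpha+2$.

Our guarantees are theoretical. We have not optimized $C_\alpha$, which diverges as $\alpha\downarrow1$, and we do not know whether nearly linear time is possible at $\alpha=1$. The algorithm requires bounds on $R$ and $\mu$, and the fitted potential need not be convex. Theorem~\ref{thm:lower} does not address the logarithms at $k=2$ and $k=2\alpha+2$. Since the relaxed transform only needs uniform control of Hessians, it may also be useful for other parametrizations of the potential.

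\appendix

\section{Omitted proofs}\label{app:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:cubes}]
Two distinct $h$-cubes from the same lattice are at $\ell^\infty$-distance at least $h/(2q)$. This proves the second claim.

Fix $x$. Say that coordinate $l$ spoils lattice $i$ if $x_l-i/q$ is at distance less than $1/(2q)$ from $\mathbb Z+\frac12$. Each of the $d$ coordinates spoils at most one of the $d+1$ lattices. Some lattice is therefore unspoiled, and it contains a point $u$ with $\chi_u(x)=1$. So $\sum_u\chi_u\ge1$, and at most $q$ terms of this sum are nonzero near any point. The derivative bounds follow from the quotient rule.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expansion}]
Let $\|f\|_{\cC^s}\le R$, and let $p_{j,u}$ be the Taylor polynomial of $f$ of degree $p$ at $h_ju$. Put $f_j=\sum_u\pi_u(\cdot/h_j)\,p_{j,u}$. Taylor's theorem gives $|f_j-f|\lesssim h_j^s$, so $f=f_0+\sum_{j\ge1}(f_j-f_{j-1})$. The function $f_0$ is a series of atoms of level $0$, with coefficients $h_0^{|\gamma|}\partial^\gamma f(h_0u)/\gamma!$ bounded by $R$. Since both families of weights sum to one,
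\[
f_j-f_{j-1}=\sum_{u,u'}\pi_u(\cdot/h_j)\,\pi_{u'}(\cdot/h_{j-1})\,(p_{j,u}-p_{j-1,u'}).
\]
The coefficient of $(x/h_j-u)^\gamma$ in the last factor is
\[
\frac{h_j^{|\gamma|}}{\gamma!}\,\partial^\gamma(f-p_{j-1,u'})(h_ju).
\]
If the two cubes meet, their centers are within $2\sqrt d\,h_j$ of each other. Taylor's theorem then bounds this coefficient by $bh_j^s$, with $b\lesssim1$ independent of $h_0$. This proves (a).

For an admissible series, the part of level $j\ge1$ has derivatives of order $i\le3$ that are $\lesssim h_j^{s-i}$, again independently of $h_0$. The series therefore converges in $\cC^2$, and the Hessians of the levels $j\ge1$ sum to $\lesssim h_0^{\alpha-1}$. Choosing $h_0\gtrsim1$ small enough gives (c). With $h_0$ fixed, the Hessian of the part of level $j\ge0$ varies between $x$ and $x'$ by
\[
\lesssim2^{-j(\alpha-1)}\big(1\wedge2^j|x-x'|\big)\le2^{-j(\alpha-1)/2}|x-x'|^\iota.
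\]
Summing over $j$ completes the proof of (b).
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}
Here constants depend on $\alpha$ and $d$. We take $\Omega=[0,1]^d$, and multiply all potentials by a fixed smooth cutoff equal to $1$ near $\Omega$. Write $\mathsf H^2(Q,Q')=\int(\sqrt{\mathrm dQ}-\sqrt{\mathrm dQ'})^2$. If $\mathsf H^2(Q,Q')\le1/n$, then the total variation distance between $Q^{\otimes n}$ and $Q'^{\otimes n}$ is bounded away from $1$. We combine this fact with the lemmas of Le Cam and Assouad \citep[Chapter 2]{Tsy}.

\paragraph{Part (a).}
Let $P$ be uniform on $[0,1]^k\times\{0\}^{d-k}$, which satisfies \textbf{(A2)} and \textbf{(A3)}. Fix a nonzero $f\in\cC_c^\infty((0,1)^k)$. Divide $[0,1]^k$ into cubes $x_i+[0,h]^k$, where $h=1/\lceil n^{1/(2\alpha-2+k)}\rceil$. For a binary vector $\epsilon$, let
\[
\varphi_\epsilon(x)=\tfrac12|x|^2+ah^2\sum_i\epsilon_i\,f\Big(\frac{x'-x_i}h\Big),\qquad a=ch^{\alpha-1},
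\]
where $x'$ denotes the first $k$ coordinates of $x$. For small $c$, \textbf{(A1)} holds, and $\nabla\varphi_\epsilon$ maps each small cube diffeomorphically onto itself with Jacobian $1+O(a)$.

Flipping one $\epsilon_i$ changes the target by $\mathsf H^2=O(a^2h^k)$, which is at most $1/n$ for small $c$. It changes the map only on the $i$th cube, by an amount of order $a^2h^{k+2}$ in squared $L^2(P)$ norm. There are $h^{-k}$ cubes, so Assouad's lemma gives a lower bound of order $a^2h^2=c^2h^{2\alpha}$. The same argument with $h=1$ and $a=cn^{-1/2}$ gives a lower bound of order $1/n$.

\paragraph{Part (b).}
By (a), it remains to prove the bound $cn^{-1/2}$. Fix $f\in\cC_c^\infty((0,1))$ with $|f''|\le\frac12$ and $f'(\frac12)\ne0$. The map $\phi(t)=t+f'(t)$ is an increasing diffeomorphism of $[0,1]$. The points $t_i=\phi^i(\frac12)$, $i\in\mathbb Z$, form a strictly monotone sequence. With $m=\lceil\sqrt{3n}\rceil$, let
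\[
P=\sum_ip_i\,\delta_{t_ie_1},\qquad p_i=\frac{(m-|i|)_+^2}Z,\qquad Z=\frac{m(2m^2+1)}3.
\]
The support lies in a segment, so \textbf{(A2)} holds for every $k\ge1$. Both potentials $\frac12|x|^2$ and $\frac12|x|^2+f(x_1)$ satisfy \textbf{(A1)}. The first map fixes $P$, and the second moves each atom to the next point of the orbit. The two targets therefore satisfy
\[
\mathsf H^2=\sum_i(\sqrt{p_i}-\sqrt{p_{i-1}})^2=\frac{2m}Z\le\frac3{m^2}\le\frac1n.
\]
The squared $L^2(P)$ distance between the two maps is at least $p_0f'(\frac12)^2\ge f'(\frac12)^2/m$. Le Cam's lemma completes the proof.\qed

\section{Proof of Theorem~\ref{thm:adaptive}}\label{app:adaptive}
Let $\alpha_1,\dots,\alpha_I$ be the points $\alpha_-+i/\log n$, $i\ge0$, that lie in $[\alpha_-,\alpha_+]$. Then $I\lesssim\log n$. Run the algorithm for each $\alpha_i$, with $2dR$ in place of $R$. Our constants are uniform on $[\alpha_-,\alpha_+]$, so all runs can share $L$, $\rho$, $r$ and Step 1, and hence also $N$ and $\beta_0$. Write $\varphi^i$, $\psi^i$ and $\Delta^i$ for the resulting functions. Using $N$ held-out observations from each measure, choose $\hat\imath$ to minimize
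\[
S_i=\frac1N\sum_{l=1}^N\big(\varphi^i(X_l)+\psi^i(Y_l)\big),
\]
and return $\nabla\varphi^{\hat\imath}$. The total cost is $\lesssim In\log^3n$.

The proof of Lemma~\ref{lem:gap} does not use the expansion of $\varphi_0$, so it applies to every run, whether or not $\alpha_i\le\alpha$. With $e_i=\int\Delta^i\dd P+C_1\beta_0$ and $f_i=\varphi^i-\varphi_0$, it gives
\begin{equation}\label{eq:ei}
\|\nabla f_i\|^2_{L^2(P)}+\int|\Delta^i|\dd P\lesssim e_i.
\end{equation}
Choose $i_*$ with $\alpha-1/\log n<\alpha_{i_*}\le\alpha$. Then $\|\varphi_0\|_{\cC^{\alpha_{i_*}+1}}\le2dR$. Replacing $\alpha$ by $\alpha_{i_*}$ changes the rates and $\ell_n$ by bounded factors. By Section~\ref{sec:sample}, $\E e_{i_*}$ therefore obeys the bounds of Theorem~\ref{thm:main}.

Condition on all the runs, and write $Y_l=T_0(\tilde X_l)$. Up to a term independent of $i$, $S_i$ is the average $\bar W_i$ of $N$ independent copies of
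\[
W_i=f_i(X)-f_i(\tilde X)+\Delta^i(\tilde X).
\]
Here $|W_i|\lesssim1$ and $\E W_i=e_i-C_1\beta_0$. For $0<t\le c$, the inequality $e^x\le1+x+x^2$ on $[-1,1]$ gives $\E\exp(\pm t(W_i-\E W_i))\le\exp(t^2\Var W_i)$. By Jensen's inequality,
\[
\Xi:=\max_i\big\{|\bar W_i-\E W_i|-t\Var W_i\big\}\qquad\text{satisfies}\qquad\E\,\Xi\le\frac{\log(2I)}{Nt}.
\]
Put $v_i=\Var W_i$. Since $\bar W_{\hat\imath}\le\bar W_{i_*}$,
\[
e_{\hat\imath}\le e_{i_*}+2\Xi+t(v_{\hat\imath}+v_{i_*}).
\]
In general $v_i\lesssim1$, and the choice $t=cN^{-1/2}$ gives $\E e_{\hat\imath}\lesssim e_{i_*}+N^{-1/2}\log(2I)$.

Under \textbf{(A3)}, $\Var_P(f_i)\le A\|\nabla f_i\|^2_{L^2(P)}$, so \eqref{eq:ei} yields
\[
v_i\le4\Var_P(f_i)+2\int(\Delta^i)^2\dd P\lesssim e_i.
\]
Taking $t\gtrsim1$ so small that $tv_i\le e_i/2$ for all $i$, we get $\E e_{\hat\imath}\lesssim e_{i_*}+N^{-1}\log(2I)$. In both cases, the theorem follows from $N\ge1\vee\nu$, \eqref{eq:nu} and \eqref{eq:ei}.\qed

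\end{document}
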